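\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\operatorname{\mathsf{P}}}
\newcommand{\E}{\operatorname{\mathsf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varepsilon}
\newcommand{\vpi}{\varphi}
\newcommand{\oA}{\overline{A}}
\newcommand{\uA}{\underline{A}}
\newcommand{\om}{\overline{m}}
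\newcommand{\um}{\underline{m}}

\begin{document}

\begin{abstract}
In the random-field Ising model on $\Z^2$ with Gaussian fields, the influence of the boundary condition on the ground state is known to decay exponentially at every strength of disorder. The known proofs shift the field by a small constant, which cannot be done for a discrete distribution. We prove exponential decay at zero temperature for every finitely supported distribution other than the point mass at $0$. This includes the bimodal field $\pm\vp$ for every $\vp>0$. The result also covers every absolutely continuous distribution and many singular ones. For a completely arbitrary distribution, we obtain exponential decay for all values of the uniform external field outside a closed set of measure zero. Degenerate ground states are allowed. The proofs are self-contained and rest on the submodularity of the energy needed to pin a set of spins.
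\end{abstract}

\title[Ground states in discrete random fields]{Exponential decay of boundary influence on planar Ising ground states in discrete random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random-field Ising model, ground states, bimodal disorder, Imry--Ma phenomenon, disagreement percolation, Bernoulli decomposition, submodular functions, tortuosity}
\subjclass[2020]{Primary: 60K35, 82B44. Secondary: 82B20, 82B43, 90C27}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Imry and Ma \cite{IM} studied ferromagnets in a quenched random field. The simplest of these has the formal Hamiltonian
\begin{equation}\label{eq:H}
H(\sigma):=-J\sum_{x\sim y}\sigma_x\sigma_y-\sum_x h_x\sigma_x,\qquad \sigma_x\in\{-1,1\},
\end{equation}
where $J>0$ and the $h_x$ are independent identically distributed (i.i.d.) random variables. They predicted that on $\Z^2$ an arbitrarily weak field destroys long-range order, even at zero temperature. Aizenman and Wehr \cite{AW} made this prediction rigorous.

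The quantitative form of the problem concerns the probability $m(L)$ that the ground-state spin at the center of a box of radius $L$ depends on the boundary condition. For strong fields, exponential decay is classical; see \cite{FI,CJN}. For Gaussian fields of any strength, Chatterjee (2018) \cite{Ch} obtained a bound of order $(\log\log L)^{-1/2}$, and Aizenman and Peled (2019) \cite{AP} obtained a power law. Ding and Xia \cite{DX} then proved that
\begin{equation}\label{eq:exp}
m(L)\le Ce^{-cL};
\end{equation}
another proof was given by Aizenman, Harel and Peled \cite{AHP}. Both papers treat positive temperatures as well.

Besides the Gaussian one, the standard choice of disorder is the \emph{bimodal} one, $h_x=\pm\vp$. Its ground states may be highly degenerate; see e.g.\ \cite{BD}. The proofs in \cite{DX,AHP} add a small constant to the field in a large box and use the fact that this hardly changes a Gaussian law. A discrete law is singular with respect to its small shifts, and to our knowledge \eqref{eq:exp} has remained open for weak bimodal fields at zero temperature.

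In this paper we prove \eqref{eq:exp} for all finitely supported laws other than $\delta_0$, for all absolutely continuous laws, and for a larger class containing both (Theorem~\ref{th:main}). For an arbitrary law we prove it at almost every external field (Theorem~\ref{th:ae}). We do not settle the case of an arbitrary law at a prescribed external field, and we consider only zero temperature.

The overall plan is that of \cite{DX,AHP}. One shows that the set of sites influenced by the boundary has no long straight paths. One deduces, in the manner of Aizenman and Burchard \cite{AB}, that its paths are much longer than their diameters. One then uses this to destroy the influence by a perturbation too small to be noticed.

Our perturbation is sparse rather than small. The law of the field on a tile of fixed size is a two-component mixture: either all the values on the tile are positive and bounded away from $0$, or they are not. Increasing the weight of the first component slightly amounts to pinning a sparse random set of spins to $+1$. Reducing a general law to a Bernoulli choice is a familiar device for random Schr\"odinger operators; see \cite{AGKW}.

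The difficulty specific to zero temperature is that an influenced spin may be reversible at an arbitrarily small cost. So the \emph{number} of influenced sites, which is the quantity used in \cite{DX,AHP}, does not control the energy absorbed by a sparse perturbation. We follow instead the energy $\ka(G)$ needed to pin a set $G$. This set function is submodular, and our estimates for it do not depend on the unit in which it is measured. They show that the pins halve the remaining cost in each of $n$ nested annuli, where $n$ is a power of the size of the box. For a finitely supported law, linear algebra allows only $O(\log n)$ halvings of a positive energy difference. Hence the cost becomes exactly zero.

\section{Statements of main results on boundary influence}\label{sec:results}

\subsection{Ground states in a box}\label{subsec:box}
Write $|x|$ for the maximum norm and $\|x\|$ for the Euclidean norm. Let
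\[
\La_r(z):=\{x\in\Z^2\colon|x-z|\le r\},\qquad \La_r:=\La_r(0).
\]
A \emph{path} is a sequence of successive nearest neighbors in $\Z^2$. For a finite $A\subset\Z^2$, let $\partial A$ be the set of sites outside $A$ that are adjacent to $A$. Let $\per A$ be the number of edges with exactly one endpoint in $A$, and let $h(A):=\sum_{x\in A}h_x$. For disjoint sets $A$ and $B$, let $e(A,B)$ be the number of edges between them. The $h_x$ are i.i.d.\ with law $\nu$.

A spin configuration in a finite set $\La$ is identified with its set $A\subseteq\La$ of plus sites. Likewise, a boundary condition is a set $\tau\subseteq\Z^2\setminus\La$. Up to a factor of $2$ and an additive constant, the energy \eqref{eq:H} is then
\begin{equation}\label{eq:E}
\EE^\tau(A):=J\per A-2J\,e(A,\tau)-h(A).
\end{equation}
The minimizers of $\EE^\tau$ over $A\subseteq\La$ are the \emph{ground states}. Among them there are a largest one, $\oA^\tau_\La$, and a smallest one, $\uA^\tau_\La$, and both are nondecreasing in $\tau$. These standard facts are recalled at the beginning of Section~\ref{sec:proofs}. The superscripts $+$ and $-$ stand for $\tau=\Z^2\setminus\La$ and $\tau=\emptyset$. Put
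\[
\om(L):=\P\big(0\in\oA^+_{\La_L}\setminus\oA^-_{\La_L}\big),\qquad
\um(L):=\P\big(0\in\uA^+_{\La_L}\setminus\uA^-_{\La_L}\big).
\]
Outside an event of probability at most $\om(L)+\um(L)$, the set of values taken by the central spin in the ground states is the same for all boundary conditions. If $\nu$ has no atoms, then the ground state is almost surely (a.s.) unique and $\om=\um=m$.

\begin{theorem}\label{th:main}
Suppose that $\nu\ne\delta_0$ and $\nu=\nu_1+\nu_2$, where the nonnegative measures $\nu_1$ and $\nu_2$ satisfy the following conditions:
\begin{enumerate}[(a)]
\item $Q(w):=\sup_{t\in\R}\nu_1([t,t+w])=O(|\log w|^{-\beta})$ as $w\downarrow0$, for every $\beta>0$;
\item either $\nu_2(\R)<\frac13$, or $\nu_2$ is purely atomic and its $k$th largest atom has mass $O(k^{-\beta})$ for every $\beta>0$.
\end{enumerate}
Then there are $C,c\in(0,\infty)$, depending only on $J$ and $\nu$, such that
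\begin{equation}\label{eq:main}
\om(L)+\um(L)\le Ce^{-cL}\quad\text{for all natural }L.
\end{equation}
\end{theorem}

All proofs are given in Section~\ref{sec:proofs}.

Taking $\nu_1=0$, one obtains \eqref{eq:main} for every finitely supported $\nu\ne\delta_0$. For an absolutely continuous $\nu$, let $\nu_1$ be its restriction to the set where the density is below a large constant. Laws with a H\"older continuous distribution function are covered too, as are their mixtures with finitely many atoms. A field exceeding $4J$ in absolute value determines its spin, so truncating the field at $\pm5J$ does not change the ground states. Hence \eqref{eq:main} also holds for every law $\nu\ne\delta_0$ on an arithmetic progression. No symmetry or moment condition is imposed.

The same rule for resolving ties has to be used under the two boundary conditions, as the next example shows.

\begin{example}
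Let $h_x=\pm4J$ with equal probabilities. With probability $2^{-5}$, the field is $-4J$ at the origin and $4J$ at its four neighbors. On this event $0\in\oA^\tau_{\La_L}\setminus\uA^\tau_{\La_L}$ for all $\tau$ and all $L\ge1$. So $\P\big(0\in\oA^+_{\La_L}\setminus\uA^-_{\La_L}\big)$ does not tend to $0$, for a purely local reason.
\end{example}

\subsection{Arbitrary laws, and ground states in the whole plane}\label{subsec:arb}

\begin{theorem}\label{th:ae}
Let $\eta_x$, $x\in\Z^2$, be i.i.d.\ real random variables with any law. Then the set of those $t\in\R$ for which the field $h_x:=\eta_x+t$ satisfies \eqref{eq:main} for some $C,c\in(0,\infty)$ is open, and its complement has Lebesgue measure zero.
\end{theorem}

\begin{corollary}\label{cor:plane}
Suppose that \eqref{eq:main} holds. Then there is a random set $\oA\subseteq\Z^2$ with the following property. For each $x$ and $L$, with probability at least $1-Ce^{-cL}$,
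\[
x\in\oA^\tau_\La\iff x\in\oA\qquad\text{for all finite }\La\supseteq\La_L(x)\text{ and all }\tau.
\]
The covariance of the events $\{x\in\oA\}$ and $\{y\in\oA\}$ is exponentially small in $|x-y|$. The same is true for the smallest ground states.
\end{corollary}

\section{Statements of related results, with discussion}\label{sec:related}

Subsection~\ref{subsec:cost} introduces the pinning cost, and Subsection~\ref{subsec:pins} concerns random pins. In Subsection~\ref{subsec:geom} these tools are applied to the geometry of the influenced set. Subsection~\ref{subsec:exhaust} shows how the cost is exhausted. No regularity of $\nu$ is needed anywhere in this section.

Only the largest ground states are considered here, and we write
\[
A^\pm_\La:=\oA^\pm_\La,\qquad D_\La:=A^+_\La\setminus A^-_\La,\qquad \EE:=\EE^\emptyset.
\]

\subsection{General properties of the pinning cost}\label{subsec:cost}
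For $X\subseteq\La$, let $A_\La[X]$ be the largest minimizer of $\EE$ among the sets $A$ with $X\subseteq A\subseteq\La$. In particular, $A_\La[\emptyset]=A^-_\La$. Define the \emph{pinning cost} and its conditional version by
\[
\ka_\La(X):=\EE(A_\La[X])-\EE(A^-_\La),\qquad \ka_\La(G\mid X):=\ka_\La(G\cup X)-\ka_\La(X).
\]
The subscript is dropped when $\La$ is clear. Say that $S\subseteq\La$ \emph{screens} $G$ if $G\subseteq A^+_\La$ and $S$ meets every path in $D_\La$ that leads from $G$ to a site adjacent to $\Z^2\setminus\La$.

\begin{proposition}\label{prop:cost}
Let $U\subseteq\La$, with $\La$ finite, and let the field be fixed.
\begin{enumerate}[(i)]
\item The set $A_\La[X]$ is nondecreasing in $X$ and in $h$, and it contains $A_U[X\cap U]$. Also, $A^+_\La\cap U\subseteq A^+_U$, with equality if $\partial U\subseteq A^+_\La$. In particular, $D_\La\cap U\subseteq D_U$.
\item The function $\ka_\La$ is nondecreasing and submodular; so $\ka_\La(G\mid X)$ is nonincreasing in $X$. One has $\ka_\La(G\mid X)=0$ if and only if $G\subseteq A_\La[X]$. If $G\subseteq U$, then $\ka_\La(G)\le\ka_U(G)$.
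\item Each connected component of $A^+_\La\setminus A_\La[X]$ contains a site adjacent to $\Z^2\setminus\La$. If $S$ screens $G$, then $\ka_\La(G\mid X)\le\ka_\La(S\mid X)$ for all $X$.
\item If $U_1,\dots,U_k\subseteq\La$ are disjoint and no $\partial U_i$ meets $A_\La[X]$, then
\[
\ka_\La(X)\ge\sum_i\ka_{U_i}(X\cap U_i).
\]
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are instances of the general theory of submodular minimization \cite{To}. Parts (i) and (iii) yield the usual finite-size criterion; cf.\ \cite{AP,DX}.

\begin{proposition}\label{prop:finite}
If $\P(D_{\La_{4r}}\cap\La_r\ne\emptyset)\le10^{-8}$ for some integer $r\ge2$, then $\om(L)\le Ce^{-cL}$ for all $L$, where $C$ and $c$ depend only on $r$.
\end{proposition}

\subsection{Random pins}\label{subsec:pins}
For the rest of this section, assume that
\begin{equation}\label{eq:bq}
\nu([b,\infty))\ge q\quad\text{for some }b>0\text{ and }q>0.
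\end{equation}
Unless stated otherwise, constants depend only on $J$, $b$ and $q$. Let $R:=\lfloor4J/b\rfloor+1$, and partition $\Z^2$ into $R\times R$ squares, called \emph{tiles}. A \emph{$p$-sample} of a finite set $V$ is a random subset that contains each site of $V$ with probability $p$, independently of the other sites and of the field.

The next proposition says that pins can be imitated by a change of the field.

\begin{proposition}\label{prop:plant}
Let $Z$ be a $p$-sample of $V$, and let $V^*$ be the union of the tiles that meet $V$. There is a random field $\tilde h\ge h$, equal to $h$ outside $V^*$, with the following properties.
\begin{enumerate}[(i)]
\item For every finite $\La\supseteq V^*$ one has $A_\La[Z]\subseteq\tilde A^-_\La$, where the tilde refers to the field $\tilde h$.
\item The law of $\tilde h$ has a density $\Theta$ with respect to that of $h$. This density depends only on the field in $V^*$, and
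\[
\E\Theta^2\le\exp\big(C_0p^2\operatorname{card}V\big),\qquad C_0:=R^2q^{-R^2}.
\]
\end{enumerate}
\end{proposition}

Thus, in a box of radius $\ell$, pins of density $o(1/\ell)$ go unnoticed.

On the other hand, pins thrown on many screening sets must either be expensive or leave little to be paid afterwards.

\begin{proposition}\label{prop:sample}
Fix the field, a finite set $\La$, and $X\subseteq\La$. Let $S_1,\dots,S_k$ be disjoint sets, each of which screens $G$. Let $Z$ be a $p$-sample of their union. Then, for all $a\ge0$ and $y>0$,
\[
\P\big(\ka(Z\mid X)\le a,\ \ka(G\mid X\cup Z)\ge y\big)\le\frac{a+y}{pky}.
\]
\end{proposition}

The bound involves $a$ and $y$ only through their ratio. This is what allows us to work with arbitrarily small energies.

\subsection{Geometry of the influenced set}\label{subsec:geom}
Take $z\in\Z^2$, natural numbers $K$ and $r$, and a unit vector $u\in\R^2$. Let $u^\perp$ be $u$ rotated by a right angle. Let $\XX(z,u,r)$ be the event that $D_{\La_{Kr}(z)}$ contains a path which stays in the strip $|\langle x-z,u^\perp\rangle|\le r$ and leads from the half-plane $\langle x-z,u\rangle\le-10r$ to the half-plane $\langle x-z,u\rangle\ge10r$.

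\begin{proposition}\label{prop:straight}
There are constants $K\ge200$, $r_0$ and $c_0>0$ such that $\P(\XX(z,u,r))\le1-c_0$ for all $z$, $u$ and $r\ge r_0$.
\end{proposition}

For Gaussian fields, estimates of this kind were proved in \cite{DX,AHP} by counting influenced sites. Our proof compares the boundary and the bulk of a large box at an energy level chosen as a quantile of the local cost.

\begin{proposition}\label{prop:tort}
There are constants $\al\in(0,1]$ and $s_0$ such that the following holds for $s_0\le s\le\ell$, with probability at least $1-25\ell^2e^{-\sqrt s/12}$. Every path in $D_{\La_{3\ell}}\cap\La_{2\ell}$ whose endpoints $x,x'$ satisfy $|x-x'|\ge s$ has at least $s^{1+\al}$ steps.
\end{proposition}

The passage from Proposition~\ref{prop:straight} to Proposition~\ref{prop:tort} is the principle of Aizenman and Burchard \cite{AB}. We include a direct proof of the version needed here.

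\subsection{Exhausting the cost}\label{subsec:exhaust}
Let $\al$ be as in Proposition~\ref{prop:tort}; any smaller positive value will do as well. For a large natural $\ell$, put
\begin{equation}\label{eq:par}
\La:=\La_{3\ell},\quad p:=\ell^{-1-\al/2},\quad n:=\lfloor\ell^{\al/8}\rfloor,\quad s:=\Big\lfloor\frac{\ell}{2n}\Big\rfloor,\quad \ell_j:=2\ell-2js.
\end{equation}
Let $Z$ be a $p$-sample of $\La_{2\ell}$. For $j=0,\dots,n$, put
\begin{equation}\label{eq:phi}
G_j:=A^+_\La\cap\La_{\ell_j},\qquad Z_j:=Z\setminus\La_{\ell_j},\qquad \vpi_j:=\ka_\La(G_j\mid Z_j).
\end{equation}
Then $\ell_n\ge\ell$ and $\vpi_0\ge\dots\ge\vpi_n\ge0$.

\begin{proposition}\label{prop:halve}
One has $\vpi_0\le8J(4\ell+1)^2$. With probability $1-O(\ell^{-\al/8})$,
\begin{equation}\label{eq:halve}
\vpi_{j+1}\le\tfrac12\vpi_j\quad\text{for all }j=0,\dots,n-1.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:suff}
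Suppose that $\P(\vpi_n>0)\to0$ as $\ell\to\infty$ through the powers of $10$. Then $\om(L)\le Ce^{-cL}$ for all $L$. Here $C$ and $c$ depend only on $J$, $b$, $q$, $\al$ and a bound on the rate of this convergence.
\end{proposition}

It remains to pass from an extremely small cost to zero cost. For atoms, this is done by the following fact. It is a variant of a lemma of Goemans that Radzik \cite{Ra} used to analyze Newton's method in combinatorial optimization.

\begin{proposition}\label{prop:arith}
Let $f\in\R^d$, and let $v_1,\dots,v_k\in\Z^d$ have coordinates bounded in absolute value by $B\ge1$. Suppose that the numbers $\langle v_i,f\rangle$ are positive and that each is at most half of the preceding one. Then
\[
k\le d\,\big(1+\log_2(d\cdot d!\,B^d)\big).
\]
\end{proposition}

\begin{remark}
The bound does not depend on $f$. For this reason, Theorem~\ref{th:main} requires no Diophantine condition on the ratio $\vp/J$ in the bimodal case. Conditions (a) and (b) of that theorem are used only to exclude a tiny positive value of $\vpi_n$. We do not know whether they can be dropped.
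\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of propositions}\label{subsec:props}

For disjoint $A,W\subseteq\La$, definition \eqref{eq:E} gives
\begin{equation}\label{eq:incr}
\EE^\tau(A\cup W)-\EE^\tau(A)=J\per W-2J\,e(W,A\cup\tau)-h(W).
\end{equation}
The right-hand side is nonincreasing in $A$, $\tau$ and $h$. In particular,
\begin{equation}\label{eq:sub}
\EE^\tau(A\cup B)+\EE^\tau(A\cap B)\le\EE^\tau(A)+\EE^\tau(B).
\end{equation}
So the minimizers among the sets containing a given $X$ are closed under unions and intersections.

Now let $\tau\subseteq\tau'$, $h\le h'$ and $X\subseteq X'$. Let $A$ be a minimizer for the data $(\tau,h,X)$, and let $B$ be the largest minimizer for $(\tau',h',X')$. Adding $W:=A\setminus B$ to $A\cap B$ does not increase the first energy. By \eqref{eq:incr}, adding $W$ to $B$ does not increase the second one. Hence
\begin{equation}\label{eq:mono}
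A\subseteq B.
\end{equation}
The corresponding statements for the smallest minimizers follow by reversing all spins and fields.

\begin{proof}[Proof of Proposition~\ref{prop:cost}]\

\textbf{(i)} The trace on $U$ of a largest minimizer in $\La$ is the largest minimizer in $U$ under the boundary condition formed by the remaining spins. Only the spins on $\partial U$ matter for this. So all the claims follow from \eqref{eq:mono}.

\textbf{(ii)} Monotonicity is clear, and so is the criterion for zero cost. Submodularity follows from \eqref{eq:sub} applied to $A_\La[X]$ and $A_\La[X']$. For $G\subseteq U$, let $A:=A^-_\La$ and $B:=A_U[G]$. Then
\[
\ka_\La(G)\le\EE(A\cup B)-\EE(A)\le\EE(B)-\EE(A\cap B)\le\EE(B)-\EE(A^-_U)=\ka_U(G).
\]

\textbf{(iii)} Let $A:=A_\La[X]$. Suppose that $W$ is a component of $A^+_\La\setminus A$ with no neighbor outside $\La$. Every neighbor of $W$ in $A^+_\La\setminus W$ lies in $A$. So, by \eqref{eq:incr},
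\[
\EE(A\cup W)-\EE(A)\le\EE^+(A^+_\La)-\EE^+(A^+_\La\setminus W)\le0,
\]
contrary to the maximality of $A$.

Now let $S$ screen $G$. The set $A^+_\La\setminus A_\La[X\cup S]$ is contained in $D_\La\setminus S$. By what was just shown, it cannot meet $G$. Thus $\ka(G\mid X\cup S)=0$, and so $\ka(G\mid X)\le\ka(G\cup S\mid X)=\ka(S\mid X)$.

\textbf{(iv)} Let $A:=A_\La[X]$ and $A_0:=A\setminus\bigcup_iU_i$. No edge joins $A\cap U_i$ to $A\setminus U_i$, so
\[
\EE(A)=\EE(A_0)+\sum_i\EE(A\cap U_i).
\]
On the other hand,
\[
\EE(A^-_\La)\le\EE\Big(A_0\cup\bigcup_iA^-_{U_i}\Big)\le\EE(A_0)+\sum_i\EE(A^-_{U_i}).
\]
Subtract, and use the inequalities $\EE(A\cap U_i)-\EE(A^-_{U_i})\ge\ka_{U_i}(X\cap U_i)$.
\end{proof}

The following Peierls-type lemma will be used twice. Given an integer $r\ge2$, let $[x]$ denote a point of $r\Z^2$ with $|x-[x]|\le r/2$, chosen by a fixed rule.

\begin{lemma}\label{lem:peierls}
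Suppose that each $z\in r\Z^2$ is declared bad or good according to the field in $\La_{4r}(z)$, and is bad with probability at most $10^{-8}$. Fix $x_0\in\Z^2$ and $k\ge1$. With probability at least $1-e^{-k}$, the following holds for every path from $x_0$ to a site $x'$ with $|x'-x_0|\ge11rk$. The path visits, in this order, sites $x_0,\dots,x_k$ such that $|x_{i+1}-x_i|>10r$ for all $i<k$ and more than half of the points $[x_0],\dots,[x_{k-1}]$ are good.
\end{lemma}

\begin{proof}
Let $x_{i+1}$ be the site that follows the last visit of the path to $\La_{10r}(x_i)$. Then $|x_{i+1}-x_i|=10r+1$. For $i<k$ the endpoint $x'$ is outside $\La_{10r}(x_i)$, so $x_0,\dots,x_k$ are well defined. Any two of these sites are more than $10r$ apart, and hence the boxes $\La_{4r}([x_i])$ are disjoint. Also, $|[x_{i+1}]-[x_i]|\le12r$, so there are at most $625^k$ possible sequences $([x_i])_{i<k}$. For each of them, the probability that at least half of its points are bad is at most $2^k10^{-4k}$. The total is at most $8^{-k}$.
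\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Call $z$ bad if $D_{\La_{4r}(z)}$ meets $\La_r(z)$. Suppose that $0\in D_{\La_L}$ and $L\ge16r$. By Proposition~\ref{prop:cost}(iii), there is a path in $D_{\La_L}\cap\La_{L-5r}$ from $0$ to a site of norm $L-5r$. By Proposition~\ref{prop:cost}(i), the point $[x]$ is bad for every site $x$ of this path. So Lemma~\ref{lem:peierls} gives $\om(L)\le e^{-k}$ with $k:=\lfloor(L-5r)/(11r)\rfloor$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plant}]
Select the tiles that meet $Z$. On each selected tile, replace every value $h_x<b$ by an independent sample from $\nu(\,\cdot\mid[b,\infty))$. This defines $\tilde h$.

\textbf{(i)} Let $T$ be a selected tile, and suppose that $W:=T\setminus\tilde A^-_\La$ is nonempty. Say $W$ contains $a_1$ full rows and $a_2$ full columns of $T$. Then $\per(T\setminus W)\ge4R-2(a_1+a_2)$ and $\operatorname{card}W\ge R(a_1+a_2)/2$. By \eqref{eq:incr}, adding $W$ to $\tilde A^-_\La$ changes the energy by at most
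\[
J\big(\per T-\per(T\setminus W)\big)-\tilde h(W)\le(4J/R-b)\operatorname{card}W<0.
\]
This is impossible. Therefore $Z\subseteq\tilde A^-_\La$, and so $\tilde A^-_\La=\tilde A_\La[Z]\supseteq A_\La[Z]$.

\textbf{(ii)} A tile $T$ is selected with some probability $p_T\le p\operatorname{card}(T\cap V)$. Let $I_T$ be the indicator of the event that the field is at least $b$ throughout $T$, and let $\pi:=\E I_T\ge q^{R^2}$. Then
\[
\Theta=\prod_T(1-p_T+p_TI_T/\pi),\qquad \E\Theta^2=\prod_T\big(1+p_T^2(1/\pi-1)\big).
\]
Finally, $\sum_Tp_T^2\le p^2R^2\operatorname{card}V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sample}]
We use a standard sampling inequality; cf.\ \cite{FMV}. Let $f$ be submodular with $f(\emptyset)=0$, and let $Z'$ be a $p$-sample of $S=\{x_1,x_2,\dots\}$. Then
\begin{equation}\label{eq:fmv}
\E f(Z')\ge pf(S).
\end{equation}
Indeed, $f(Z')$ is at least the sum of the increments $f(\{x_1,\dots,x_i\})-f(\{x_1,\dots,x_{i-1}\})$ over those $i$ for which $x_i\in Z'$.

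Let $Z^j:=Z\cap(S_1\cup\dots\cup S_j)$ and
\[
\xi_j:=\min\big(y,\ \ka(Z\cap S_j\mid X\cup Z^{j-1})\big).
\]
Let $I_j$ be the indicator of the event
\[
\big\{\ka(Z^{j-1}\mid X)\le a,\ \ \ka(G\mid X\cup Z^{j-1})\ge y\big\}.
\]
Considering the last $j$ with $I_j=1$, one sees that $\sum_jI_j\xi_j\le a+y$.

Given $Z^{j-1}$, the function $f:=\min\big(y,\ka(\,\cdot\mid X\cup Z^{j-1})\big)$ is submodular, being a truncation of a nondecreasing submodular function. If $I_j=1$, then $f(S_j)=y$ by Proposition~\ref{prop:cost}(iii). So \eqref{eq:fmv} gives $\E I_j\xi_j\ge py\E I_j$, whence $py\sum_j\E I_j\le a+y$. It remains to note that all the $I_j$ equal $1$ on the event in the proposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
Let $N$ be a large absolute constant, to be fixed in Step~4. Put
\[
K:=80N+200,\qquad r_0:=\max(R,4),\qquad \theta:=N^{-3/4}.
\]
Suppose that $\P(\XX(z,u,r))>1-\vp$ for some $z$, $u$, $r\ge r_0$ and $\vp\in(0,\frac12)$. The same then holds for all $z$ and for all rotations of $u$ by right angles. We shall reach a contradiction if $\vp$ is below a constant.

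Write $B_z:=\La_{15r}(z)$, and define the local cost
\[
Y_z:=\ka_{B_z}\big(A^+_{B_z}\cap\La_{2r}(z)\big).
\]
On $\XX(z,u,r)$, the set $D_{B_z}$ meets $\La_{2r}(z)$, so that $Y_z>0$. Thus $\P(Y_0>0)>\frac12>\theta$. It follows that $w:=\inf\{t\ge0\colon\P(Y_0>t)\le\theta\}$ satisfies
\begin{equation}\label{eq:quant}
0<w<\infty,\qquad \P(Y_0>w)\le\theta\le\P(Y_0\ge w).
\end{equation}
We work in $\La:=\La_{(40N+100)r}$, with the set of centers $\mathcal C:=40r\{-N,\dots,N\}^2$. The boxes $B_z$, $z\in\mathcal C$, are disjoint and lie in $\La':=\La_{(40N+15)r}$. Let $Z$ be a $(4/r)$-sample of $V:=\bigcup_{z\in\mathcal C}\La_{3r}(z)$, and let $\tilde h$ be as in Proposition~\ref{prop:plant}.

\fbox{Step 1.} \emph{With probability $1-O(N^{-1/2})$,}
\begin{equation}\label{eq:upper}
\ka_\La(A^+_\La\cap\La')\le C_1Nw,
\end{equation}
\emph{where $C_1$ and the implied constant are absolute.}

Consider the band $(40N+20)r\le|x|\le(40N+80)r$. It contains at most $C_1N$ points $y\in r\Z^2$, and $B_y\subseteq\La$ for each of them. Call such a point $y$ light if $Y_y\le w$, and heavy otherwise. By \eqref{eq:quant} and independence, the probability that there are two heavy points $y,y'$ with $39r\le|y-y'|\le41r$ is $O(N\theta^2)=O(N^{-1/2})$.

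Suppose there is no such pair. A path across the band contains two sites $x,x'$ of the band with $|x-x'|=40r$. The points $[x]$ and $[x']$ lie in the band, and one of them is light. Hence the union of the sets $A^+_\La\cap\La_{2r}(y)$ over the light points $y$ screens $A^+_\La\cap\La'$. By Proposition~\ref{prop:cost}(i),(ii), each of these sets has $\ka_\La$-cost at most $Y_y\le w$. Now \eqref{eq:upper} follows from Proposition~\ref{prop:cost}(iii) and subadditivity.

\fbox{Step 2.} \emph{Let $X_z:=Z\cap A^+_{B_z}\cap\La_{3r}(z)$. With probability $1-O(N^{-5/4})$,}
\begin{equation}\label{eq:lower}
\sum_{z\in\mathcal C}\ka_{B_z}(X_z)\ge\tfrac12N^{5/4}w.
\end{equation}

Fix $z\in\mathcal C$ and a field with $Y_z\ge w$. In the box $B_z$, each of the $r$ disjoint sets
\[
S_j:=A^+_{B_z}\cap\{x\colon|x-z|=2r+j\},\qquad j=1,\dots,r,
\]
screens $G:=A^+_{B_z}\cap\La_{2r}(z)$. Let $Z':=Z\cap\bigcup_jS_j$, so that $Z'\subseteq X_z$. If $\ka_{B_z}(X_z)\le Y_z/2$, then $\ka_{B_z}(Z')\le Y_z/2$, and so $\ka_{B_z}(G\mid Z')\ge Y_z/2$. By Proposition~\ref{prop:sample}, this has conditional probability at most $\frac12$.

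Thus the events $\{\ka_{B_z}(X_z)>w/2\}$, $z\in\mathcal C$, have probability at least $\theta/2$ each. They are independent, and the expected number of those that occur is at least $2N^{5/4}$. Chebyshev's inequality gives \eqref{eq:lower}.

\fbox{Step 3.} Say that $z\in\mathcal C$ is \emph{walled} if there is a set $U$ with
\[
\La_{3r}(z)\subseteq U\subseteq\La_{14r}(z)\quad\text{and}\quad\partial U\subseteq D_\La.
\]
\emph{With probability at least $1-\vp'$, every $z\in\mathcal C$ is walled both for $h$ and for $\tilde h$. Here $\vp'$ depends only on $\vp$, $N$ and $C_0$, and $\vp'\to0$ as $\vp\to0$.}

Let $v$ be a lattice point nearest to $6ru^\perp$. Consider the event $\XX(z+v,u,r)$ and its three rotations about $z$ by right angles. All four occur with probability at least $1-4\vp$.

Use the coordinates $x_1:=\langle x-z,u\rangle$ and $x_2:=\langle x-z,u^\perp\rangle$. After trimming, the first of the four paths lies in the rectangle
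\[
|x_1|\le10r+2,\qquad 5r-1\le x_2\le7r+1,
\]
and leads from $x_1\le-10r+1$ to $x_1\ge10r-1$. The other three lie in the rotated rectangles. Consecutive paths cross. So their union separates the square $\{|x_1|,|x_2|<5r-1\}$, which contains $\La_{3r}(z)$, from infinity. This union lies within Euclidean distance $14r$ of $z$. It is contained in $D_\La$, because each of the four boxes of radius $Kr$ contains $\La$. Hence $z$ is walled.

So the probability that some center is not walled for $h$ is at most $\vp_1:=4\vp(2N+1)^2$. For $\tilde h$, it is at most $(\vp_1\E\Theta^2)^{1/2}$ by the Cauchy--Schwarz inequality. Also, $\E\Theta^2\le\exp\big(784\,C_0(2N+1)^2\big)$ by Proposition~\ref{prop:plant}(ii).

\fbox{Step 4.} Fix $N$ so that $N^{1/4}>2C_1$ and the exceptional probabilities in Steps~1 and~2 add up to less than $\frac12$. If $\vp$ is so small that $\vp'<\frac12$, then the conclusions of all three steps hold for some outcome. Fix such an outcome, and let $X:=\bigcup_{z\in\mathcal C}X_z$.

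Let $U$ be a set that walls $z$ for $h$. By Proposition~\ref{prop:cost}(i), $A^+_\La\cap U=A^+_U\supseteq A^+_{B_z}\cap U$. So $X\subseteq A^+_\La\cap\La'$, and \eqref{eq:upper} gives $\ka_\La(X)\le C_1Nw$.

Let $\tilde U_z$ be a set that walls $z$ for $\tilde h$. Then $\partial\tilde U_z$ misses $\tilde A^-_\La$, which contains $A_\La[Z]$ and hence $A_\La[X]$. By Proposition~\ref{prop:cost}(iv),(ii) and \eqref{eq:lower},
\[
\ka_\La(X)\ge\sum_z\ka_{\tilde U_z}(X_z)\ge\sum_z\ka_{B_z}(X_z)\ge\tfrac12N^{5/4}w>C_1Nw.
\]
This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tort}]
Let $M\ge120K$ be a large integer constant. Put
\[
N:=M^3,\qquad r_*:=\max(r_0,2N),\qquad r_j:=r_*N^j.
\]
The \emph{displacement} of a path is the Euclidean distance between its endpoints. Call $z\in\Z^2$ \emph{$j$-bad} if $D_{\La_{4r_j}(z)}$ contains a path that starts in $\La_{r_j}(z)$, has displacement at least $r_j$, and has fewer than $(N+1)^j$ steps. Let $q_j$ be the probability of this event, so that $q_0=0$.

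In Steps~1 and~2 we bound $q_{j+1}$ in terms of $q_j$. There we write
\[
r:=r_j,\qquad \rho:=M^2r,\qquad D:=D_{\La_{4Nr}},\qquad \Gamma:=r\Z^2\cap\La_{3Nr}.
\]
The number of ordered pairs of points of $\Gamma$ is $P:=(6N+1)^4$.

\fbox{Step 1.} Take $a,a'\in\Gamma$ with $\|a-a'\|\ge Nr/2$. Call this pair \emph{straight} if $D$ contains a path that starts within Euclidean distance $r$ of $a$, ends within Euclidean distance $r$ of $a'$, and stays within distance $\rho/2$ of the line through $a$ and $a'$.

Let $u$ be the direction of $a'-a$, and let $k:=\lfloor M/(6K)\rfloor-1$. For $i=1,\dots,k$, let $z_i$ be a lattice point nearest to $a+3K\rho iu$. The boxes $\La_{K\rho}(z_i)$ are disjoint and lie in $\La_{4Nr}$. If the pair is straight, then all the independent events $\XX(z_i,u,\rho)$ occur. So, by Proposition~\ref{prop:straight}, the probability that some pair is straight is at most $P(1-c_0)^k$.

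Also, the probability that $\Gamma$ contains two $j$-bad points $y,y'$ with $|y-y'|>8r$ is at most $Pq_j^2$.

\fbox{Step 2.} Suppose that neither of these two events occurs. We show that the origin is not $(j+1)$-bad.

Take a path in $D$ starting at some $x_0\in\La_{Nr}$, stopped at its first site $x_1$ with $\|x_1-x_0\|\ge Nr$. The pair $a:=[x_0]$, $a':=[x_1]$ is not straight. Hence the path has a site $x_2$ at a distance greater than $\rho/2$ from the line through $a$ and $a'$. Therefore
\[
\|x_0-x_2\|+\|x_2-x_1\|\ge\sqrt{(N-2)^2r^2+\rho^2}-2r\ge(N+M/3-4)\,r.
\]

The sites $x\in\La_{3Nr}$ for which $[x]$ is $j$-bad form a set $F$ of Euclidean diameter at most $13r$. Split the path at $x_2$. From each of the two halves, delete the portion from its first to its last visit to $F$, inclusive. At most four subpaths remain. They avoid $F$, and the sum of their displacements is at least $(N+M/3-34)r$.

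Cut each subpath into consecutive pieces, ending a piece as soon as its displacement is at least $r$. Each piece has displacement less than $r+1$. Since $r\ge2N$, the number of complete pieces is at least
\[
\frac{(N+M/3-34)\,r}{r+1}-4\ge N+\frac M3-39\ge N+1.
\]
A complete piece starting at $x$ lies in $D_{\La_{4r}([x])}$, and $[x]$ is not $j$-bad. So it has at least $(N+1)^j$ steps. Thus the whole path has at least $(N+1)^{j+1}$ steps, as claimed.

\fbox{Step 3.} We have shown that $q_{j+1}\le P(1-c_0)^k+Pq_j^2$. Since $P$ is polynomial in $M$, one can fix $M$ so large that $P(1-c_0)^k\le1/(4P)$. By induction, $q_j\le1/(2P)\le10^{-8}$ for all $j$.

Define $\al_0\in(0,1)$ by $N^{1+\al_0}=N+1$. For a large $s$, choose $j$ with $\sqrt s/N<r_j\le\sqrt s$. Apply Lemma~\ref{lem:peierls} to the $j$-bad points, for all $x_0\in\La_{2\ell}$, with $r=r_j$ and with
\[
k':=\lfloor s/(11r_j)\rfloor\ge\sqrt s/12
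\]
in place of $k$. The exceptional probability is at most $25\ell^2e^{-\sqrt s/12}$.

Outside the exceptional event, take any path as in the proposition. Whenever $[x_i]$ is good, the path makes at least $(N+1)^j=(r_j/r_*)^{1+\al_0}$ steps between $x_i$ and $x_{i+1}$. So the total number of steps is at least $\frac12k'(r_j/r_*)^{1+\al_0}$, which is at least a positive constant times $s^{1+\al_0/2}$. It remains to take $\al:=\al_0/3$ and $s_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:halve}]
If $x\in A^+_\La$, then $h_x\ge-4J$, and so $\ka(\{x\})\le8J$ by \eqref{eq:incr}. The bound on $\vpi_0$ follows by subadditivity.

Fix a field for which the conclusion of Proposition~\ref{prop:tort} holds with the $s$ defined in \eqref{eq:par}. Let $k:=\lfloor s^{1+\al}\rfloor$, and fix $j<n$. For $i=1,\dots,k$, let $S_i$ be the set of sites whose graph distance from $D_\La\cap\La_{\ell_{j+1}}$, measured within $D_\La\cap\La_{\ell_j}$, equals $i$. These sets are disjoint, and their union $S$ lies in $G_j\setminus\La_{\ell_{j+1}}$. A path in $D_\La$ from $\La_{\ell_{j+1}}$ is at graph distance at least $k$ when it first reaches the norm $\ell_j$. So each $S_i$ screens $G_{j+1}$.

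Condition on $Z_j$. If $\vpi_j=0$, then $\vpi_{j+1}=0$. Otherwise, note that $Z\cap S$ is a $p$-sample of $S$, and that
\[
\ka(Z\cap S\mid Z_j)\le\vpi_j,\qquad \vpi_{j+1}\le\ka\big(G_{j+1}\mid Z_j\cup(Z\cap S)\big).
\]
Proposition~\ref{prop:sample}, with $a=\vpi_j$ and $y=\vpi_j/2$, shows that the inequality $\vpi_{j+1}>\vpi_j/2$ has conditional probability at most $3/(pk)$. By \eqref{eq:par},
\[
\frac{3n}{pk}=O\big(n^{2+\al}\ell^{-\al/2}\big)=O(\ell^{-\al/8}).
\]
The exceptional probability in Proposition~\ref{prop:tort} is of smaller order.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:suff}]
Let $\ell\ge R$. There are $48$ points $y\in\ell\Z^2$ with $|y|=6\ell$, and the boxes $\La_\ell(y)$ cover the set $\{|x|=6\ell\}$. Let $V$ be the union of the boxes $\La_{2\ell}(y)$. Let $Z$ now be a $p$-sample of $V$, with $p$ as in \eqref{eq:par}, and let $\tilde h$ and $\Theta$ be as in Proposition~\ref{prop:plant}. Note that $V^*\subseteq\La_{10\ell}\setminus\La_\ell$.

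Let $\mathcal B$ be the event that, for at least one of these points $y$,
\[
A^+_{\La_{3\ell}(y)}\cap\La_\ell(y)\not\subseteq A_{\La_{3\ell}(y)}[Z\cap\La_{2\ell}(y)].
\]
Then $\P(\mathcal B)\le48\P(\vpi_n>0)$. Both $\mathcal B$ and $\Theta$ are independent of the event $\mathcal I:=\{0\in D_{\La_\ell}\}$.

Suppose that $0\in D_{\La_{10\ell}}$; then $\mathcal I$ occurs. Suppose also that $\mathcal B$ does not occur. By Proposition~\ref{prop:cost}(i), the set $A^+_{\La_{10\ell}}\setminus A_{\La_{10\ell}}[Z]$ then misses $\{|x|=6\ell\}$. By Proposition~\ref{prop:cost}(iii), it does not contain $0$. Hence $0\in\tilde A^-_{\La_{10\ell}}\setminus A^-_{\La_{10\ell}}$. Since $A^-_{\La_{10\ell}}\subseteq\tilde A^-_{\La_{10\ell}}$, we get
\begin{align*}
\om(10\ell)&\le\P(\mathcal I\cap\mathcal B)+\P\big(\mathcal I,\ 0\in\tilde A^-_{\La_{10\ell}}\big)-\P\big(\mathcal I,\ 0\in A^-_{\La_{10\ell}}\big)\\
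&\le\big(\P(\mathcal B)+\E|\Theta-1|\big)\,\om(\ell).
\end{align*}
Here $(\E|\Theta-1|)^2\le\E\Theta^2-1\to0$, because $p^2\operatorname{card}V=O(\ell^{-\al})$.

So $\om(10\ell)\le10^{-3}\,\om(\ell)$ for all large enough powers $\ell$ of $10$. Therefore
\[
\P(D_{\La_{4r}}\cap\La_r\ne\emptyset)\le(2r+1)^2\,\om(r)\to0
\]
as $r\to\infty$ through the powers of $10$. Now use Proposition~\ref{prop:finite}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arith}]
Let $g$ be the least integer with $2^g>d\cdot d!\,B^d$. Suppose that some $v_i$ lies in the span of the vectors $v_{i'}$ with $i'\ge i+g$. Express it through at most $d$ linearly independent vectors among them. By Cramer's rule, each coefficient is a ratio of integer determinants, and so is at most $d!\,B^d$ in absolute value. Hence
\[
\langle v_i,f\rangle\le d\cdot d!\,B^d\,2^{-g}\langle v_i,f\rangle<\langle v_i,f\rangle,
\]
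which is impossible. So $v_1,v_{1+g},v_{1+2g},\dots$ are linearly independent, and $k\le dg$.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:mainproofs}

In the next two proofs we use the notation \eqref{eq:par} and \eqref{eq:phi}, together with
\[
w:=2^{-n/4},\qquad j_0:=\lceil n/2\rceil.
\]
By Proposition~\ref{prop:halve}, for large $\ell$, inequalities \eqref{eq:halve} imply that
\begin{equation}\label{eq:small}
\vpi_j\le w\quad\text{for }j_0\le j\le n.
\end{equation}
Let $F_j:=A_\La[Z_j\cup G_j]\setminus A_\La[Z_j]$. By the definition of $\ka$,
\begin{equation}\label{eq:F}
0<\ka(\{x\}\mid Z_j)\le\vpi_j\quad\text{for all }x\in F_j,
\end{equation}
and $F_j\ne\emptyset$ whenever $\vpi_j>0$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Reversing all spins and fields interchanges $\om$ and $\um$, and it preserves the hypotheses. So we may assume \eqref{eq:bq}. We first show that $\P(\vpi_n>0)\to0$.

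Mark the sites independently as \emph{regular} or \emph{irregular}, in such a way that the two parts of the law of $h_x$ are $\nu_1$ and $\nu_2$, respectively. For $x\notin Z_j$ one has
\[
\ka(\{x\}\mid Z_j)=\max(0,\ \zeta-h_x),
\]
where $\zeta$ depends only on $Z_j$ and on the field at the other sites. So the probability that
\[
0<\ka(\{x\}\mid Z_j)\le w\quad\text{for some regular }x\in\La\text{ and some }j\le n
\]
is at most $49\ell^2(n+1)Q(w)$. This tends to $0$ by condition (a), since $|\log w|$ is of order $\ell^{\al/8}$.

In view of \eqref{eq:small} and \eqref{eq:F}, it is therefore enough to show that the following event has vanishing probability:
\begin{equation}\label{eq:rest}
\begin{gathered}
\vpi_n>0,\quad\text{inequalities \eqref{eq:halve} hold,}\\
\text{and all the sites of }F_j\text{ are irregular for }j_0\le j\le n.
\end{gathered}
\end{equation}

\emph{Case 1: $\nu_2$ is purely atomic, as in condition (b).} Let $f_1,\dots,f_d$ be the locations of its $d:=\lfloor n^{1/3}\rfloor$ largest atoms, or of all its atoms if there are fewer. With probability tending to $1$, the field takes one of these values at each irregular site of $\La$. In that case, on the event \eqref{eq:rest}, for $j_0\le j\le n$,
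\[
\vpi_j=J\big(\per A_\La[Z_j\cup G_j]-\per A_\La[Z_j]\big)-h(F_j)=\langle v_j,(J,f_1,\dots,f_d)\rangle.
\]
Here $v_j$ is an integer vector with coordinates at most $4\operatorname{card}\La$ in absolute value. Proposition~\ref{prop:arith} now gives
\[
n-j_0+1=O(d^2\log\ell)=O(n^{2/3}\log\ell),
\]
which is false for large $\ell$.

\emph{Case 2: $\nu_2(\R)<\frac13$.} On the event \eqref{eq:rest}, there is a site in $G_n\setminus A_\La[Z_n]$, and this site belongs to $A^+_\La\setminus A_\La[Z_{j_0}]$. By Proposition~\ref{prop:cost}(iii), it is joined to $\{|x|=\ell_{j_0}\}$ by a path in $G_{j_0}\setminus A_\La[Z_{j_0}]\subseteq F_{j_0}$. For large $\ell$ one has $\ell_{j_0}-\ell_n\ge\ell/4$. So $\La$ contains a self-avoiding path of at least $\ell/4$ irregular sites. The probability of this is $O\big(\ell^2(3\nu_2(\R))^{\ell/4}\big)$, which tends to $0$.

Thus $\P(\vpi_n>0)\to0$ in both cases, and Proposition~\ref{prop:suff} gives $\om(L)\le Ce^{-cL}$.

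To treat $\um$, apply this result to the field $h-\iota$, where $0<\iota\le b/2$. This field satisfies \eqref{eq:bq} with $b/2$ in place of $b$. It has the same function $Q$, and the shifted $\nu_2$ has the same total mass and the same masses of atoms. The estimates above involve nothing else, so $C$ and $c$ can be taken independent of $\iota$. For fixed $h$ and $L$ and all small enough $\iota$, the largest ground states for $h-\iota$ are the smallest ground states for $h$. Letting $\iota\downarrow0$, we get $\um(L)\le Ce^{-cL}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ae}]\

\fbox{Openness.} Let $\pi(t,r)$ be the larger of the probabilities that $\oA^+_{\La_{4r}}\setminus\oA^-_{\La_{4r}}$ meets $\La_r$ and that $\uA^+_{\La_{4r}}\setminus\uA^-_{\La_{4r}}$ meets $\La_r$, for the field $\eta+t$. If $\pi(t,r)<10^{-8}$ for some $r\ge2$, then \eqref{eq:main} holds, by Proposition~\ref{prop:finite} applied to $h$ and $-h$. Conversely, \eqref{eq:main} implies that $\pi(t,r)\to0$ as $r\to\infty$.

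Fix $\eta$ and $r$. For $t'$ slightly above $t$, the ground state under either of the two boundary conditions is unique and equals the largest one at $t$. For $t'$ slightly below $t$, it equals the smallest one at $t$. Hence $\limsup_{t'\to t}\pi(t',r)\le\pi(t,r)$, and the openness follows.

\fbox{Full measure.} Take $\al=1/i$ with a natural $i$. The quantities $p$, $n$, $w$ and the random set $Z_n$ do not depend on $t$. Fix $\eta$, $Z_n$ and $x\in\La$. The function $t\mapsto\ka(\{x\}\mid Z_n)$ is continuous and piecewise linear, with right derivative
\[
\operatorname{card}A_\La[Z_n]-\operatorname{card}A_\La[Z_n\cup\{x\}].
\]
This derivative is at most $-1$ wherever the function is positive. So the function takes values in $(0,w]$ on a set of length at most $w$. Let $\psi_\ell(t)$ be the probability that $0<\ka(\{x\}\mid Z_n)\le w$ for some $x\in\La$. By Fubini's theorem,
\[
\int_\R\psi_\ell(t)\,dt\le49\ell^2w.
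\]
These bounds are summable over the powers $\ell$ of $10$. Hence, for almost every $t$ and all $i$, one has $\psi_\ell(t)\to0$ along this sequence.

Take such a $t$ with $\P(\eta_0+t>0)>0$. Then \eqref{eq:bq} holds for some $b$ and $q$, and Proposition~\ref{prop:tort} holds with $\al=1/i$ for some $i$. By \eqref{eq:small}, \eqref{eq:F} and Proposition~\ref{prop:halve},
\[
\P(\vpi_n>0)\le\psi_\ell(t)+O(\ell^{-\al/8})\to0.
\]
So $\om$ decays exponentially, by Proposition~\ref{prop:suff}. By spin reversal, $\um$ decays exponentially for almost every $t$ with $\P(\eta_0+t<0)>0$. These two cases cover all $t$, with at most one exception.

Finally, fix $\eta$, a box and a boundary condition. If the largest and smallest ground states differ at $t$, then the minimal energy has a corner at $t$. This happens for only finitely many $t$. By Fubini's theorem, $\om=\um$ for almost every $t$, which completes the proof.
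\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
The sets $\oA^-_{\La_L}$ increase with $L$; let $\oA$ be their union. By \eqref{eq:mono}, if $\La\supseteq\La_L(x)$, then
\[
\oA^-_{\La_L(x)}\subseteq\oA^\tau_\La\cap\La_L(x)\subseteq\oA^+_{\La_L(x)}
\]
for every $\tau$. The same inclusions hold with $\oA$ in place of $\oA^\tau_\La$. The two extreme sets agree at $x$ with probability $1-\om(L)$, which proves the first claim.

For the second claim, take the largest $L$ with $2L<|x-y|$. The events $\{x\in\oA^-_{\La_L(x)}\}$ and $\{y\in\oA^-_{\La_L(y)}\}$ are independent. They differ from $\{x\in\oA\}$ and $\{y\in\oA\}$ with probability at most $\om(L)$ each. The smallest ground states are treated by spin reversal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and A.~Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} \textbf{99} (1999), 419--453.

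\bibitem{AGKW} M.~Aizenman, F.~Germinet, A.~Klein and S.~Warzel, On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, \emph{Probab. Theory Related Fields} \textbf{143} (2009), 219--238.

\bibitem{AHP} M.~Aizenman, M.~Harel and R.~Peled, Exponential decay of correlations in the 2D random field Ising model, \emph{J. Stat. Phys.} \textbf{180} (2020), 304--331.

\bibitem{AP} M.~Aizenman and R.~Peled, A power-law upper bound on the correlations in the 2D random field Ising model, \emph{Comm. Math. Phys.} \textbf{372} (2019), 865--892.

\bibitem{AW} M.~Aizenman and J.~Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} \textbf{130} (1990), 489--528.

\bibitem{BD} S.~Bastea and P.~M.~Duxbury, Ground state structure of random magnets, \emph{Phys. Rev. E} \textbf{58} (1998), 4261--4265.

\bibitem{CJN} F.~Camia, J.~Jiang and C.~M.~Newman, A note on exponential decay in the random field Ising model, \emph{J. Stat. Phys.} \textbf{173} (2018), 268--284.

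\bibitem{Ch} S.~Chatterjee, On the decay of correlations in the random field Ising model, \emph{Comm. Math. Phys.} \textbf{362} (2018), 253--267.

\bibitem{DX} J.~Ding and J.~Xia, Exponential decay of correlations in the two-dimensional random field Ising model, \emph{Invent. Math.} \textbf{224} (2021), 999--1045.

\bibitem{FMV} U.~Feige, V.~S.~Mirrokni and J.~Vondr\'ak, Maximizing non-monotone submodular functions, \emph{SIAM J. Comput.} \textbf{40} (2011), 1133--1153.

\bibitem{FI} J.~Fr\"ohlich and J.~Z.~Imbrie, Improved perturbation expansion for disordered systems: beating Griffiths singularities, \emph{Comm. Math. Phys.} \textbf{96} (1984), 145--180.

\bibitem{IM} Y.~Imry and S.-K.~Ma, Random-field instability of the ordered state of continuous symmetry, \emph{Phys. Rev. Lett.} \textbf{35} (1975), 1399--1401.

\bibitem{Ra} T.~Radzik, Newton's method for fractional combinatorial optimization, in \emph{Proc. 33rd IEEE Symposium on Foundations of Computer Science} (1992), 659--669.

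\bibitem{To} D.~M.~Topkis, Minimizing a submodular function on a lattice, \emph{Oper. Res.} \textbf{26} (1978), 305--321.

\end{thebibliography}

\end{document}
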